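\documentclass[12pt]{amsart}
\usepackage[top=3cm, bottom=3.5cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\usepackage[parfill]{parskip}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{question}{Question}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\dv{div}
\newcommand{\eps}{\varepsilon}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\oP}{\overline P}

\begin{document}

\title{Existence of toric Gauntlett--Kim metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for toric solutions of the Gauntlett--Kim equation on bundles of toric orbifold surfaces over a Riemann surface, by extending estimates of Chen--Cheng and Shen to this sixth order equation. The answer is an explicit condition on the chords of the moment polygon. For products with a curve of positive genus, the Futaki invariant is the only obstruction.
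\end{abstract}
\maketitle

\section{Introduction}

On toric varieties, the solvability of a curvature equation can often be read off from the moment polytope. Wang--Zhu \cite{WZ} showed that the Futaki invariant is the only obstruction to K\"ahler--Einstein metrics on toric Fano manifolds. Futaki--Ono--Wang \cite{FOW} proved the analogue for Sasaki--Einstein metrics, and so established the existence of the $AdS_5$ solutions of supergravity attached to toric Calabi--Yau cones. For constant scalar curvature there are further obstructions, and Donaldson \cite{D02,D09} settled the case of toric surfaces. The general analytic theory is due to Chen--Cheng \cite{CC}. Their estimates were carried over to Hermitian metrics by Shen \cite{Shen}.

This paper concerns the equation that governs $AdS_3$ solutions. Let $\omega$ be a K\"ahler metric with Ricci form $\rho$, scalar curvature $s=\tr_\omega\rho$ and Laplacian $\Delta=\tr_\omega\ddb$. We call $\omega$ a \textit{Gauntlett--Kim (GK) metric} if
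\begin{equation}\label{GK}
\Delta s=\sigma_2(\rho):=\tfrac12(s^2-|\rho|^2),\qquad s>0 .
\end{equation}
In Riemannian notation this is $\Box R=\frac12R^2-R_{ij}R^{ij}$. In complex dimension three, a GK metric determines a supersymmetric $AdS_3\times Y_7$ solution of type IIB supergravity, where $Y_7$ is a circle orbibundle over the threefold \cite{Kim,GK}. In dimension two, it determines a non-K\"ahler threefold with a pluriclosed metric of vanishing Bismut Ricci form \cite{ABLS,ALL}.

Couzens--Gauntlett--Martelli--Sparks \cite{CGMS} found a finite dimensional extremal problem that computes the invariants of a solution, provided that the solution exists. Gauntlett--Martelli--Sparks \cite{GMS} worked it out for all toric fibrations over a Riemann surface, leaving existence open (see also \cite{GMS2,GMS3}). Apostolov--Lahdili--Lee \cite{ALL} gave \eqref{GK} a moment map interpretation, proved obstructions of Futaki and Matsushima type and a deformation theorem, and raised the problem of finding a stability condition. To our knowledge, the solutions in the literature come from explicit ans\"atze, as in \cite{BB,BBC,CGMS,DGK,ALL}, or from small deformations of these.

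We now describe the setting. Let
$$P=\{x\in\mathbb R^2:\ \ell_a(x)=\nu_a\cdot x+\lambda_a>0,\ a=1,\dots,N\}$$
be a polygon with $N$ edges and normals $\nu_a\in\mathbb Z^2$, which need not be primitive. Let $Y$ be the corresponding toric orbifold surface. Let $\Sigma$ be a compact Riemann surface with a metric $\omega_\Sigma$ whose Ricci form is $k\omega_\Sigma$, $k\in\mathbb R$. Let $X\to\Sigma$ be the $Y$-bundle associated to a principal $\mathbb T^2$-bundle with curvature $p\otimes\omega_\Sigma$, $p\in\mathbb R^2$. An affine function $w(x)=w_0+p\cdot x$ that is positive on $\oP$ then determines a K\"ahler class on $X$. A metric in this class is \textit{toric} if it is built from $w\,\omega_\Sigma$ and a $\mathbb T^2$-invariant metric on $Y$, as in \eqref{ansatz} below.

\begin{question}
For which data $(P,w,k)$ is there a toric GK metric on $X$?
\end{question}

Let $P_\eps=\{\ell_a>-\eps \text{ for all } a\}$ and define
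$$K(f)=\frac{d}{d\eps}\Big|_{\eps=0}\int_{P_\eps}f\,(w+\eps k)\,dx,\qquad
L(f)=\frac{d^2}{d\eps^2}\Big|_{\eps=0}\int_{P_\eps}f\,(w+\eps k)\,dx .$$
A \textit{crease} is a function $\ell_+=\max(\ell,0)$, where $\ell$ is affine and changes sign in $P$. The value $L(\ell_+)$ is an explicit boundary integral, see \eqref{Lbdry}. We consider two conditions:
\begin{itemize}
\item[(F)] $L(f)=0$ for every affine function $f$;
\item[(S)] $L(\ell_+)>0$ for every crease $\ell_+$.
\end{itemize}
Condition (F) consists of three equations. They say that $c_1(X)^2\cdot[\omega]=0$ and that the Futaki invariant of \eqref{GK} vanishes on the torus. Our answer to Question 1 is the following.

\begin{thm}\label{main}
There is a toric GK metric on $X$ in the class determined by $(P,w)$ if and only if \emph{(F)} and \emph{(S)} hold.
\end{thm}

In contrast with the constant scalar curvature problem, the stability condition is automatic in a large class of cases.

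\begin{thm}\label{auto}
Suppose that $p=0$ and $k\le0$, that is, $X=\Sigma\times Y$ and $\Sigma$ has positive genus. Then there is a toric GK metric if and only if \emph{(F)} holds. In particular, a K\"ahler class on a toric orbifold surface contains a torus invariant GK metric if and only if $c_1^2=0$ and the Futaki invariant of \eqref{GK} vanishes on the torus.
\end{thm}

This is the counterpart of \cite{WZ,FOW} for the $AdS_3\times T^2\times Y_5$ backgrounds of \cite{CGMS}, and for the untwisted products with a hyperbolic surface. For example, if $Y$ is the blow-up of $\mathbb P^2$ at three general points and $k<0$, then every centrally symmetric moment hexagon gives a solution, for exactly one value of $w$. When $p\ne0$ or $k>0$, we do not decide whether (S) can fail while (F) holds.

Theorem \ref{auto} also gives new non-K\"ahler examples. Those of \cite{ALL} live on $S^3\times S^3$ and $S^1\times S^2\times S^3$.

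\begin{corollary}\label{bhe}
For every $j\ge1$, the manifold $S^1\times\#_{12j-3}(S^2\times S^3)$ has a complex structure with a pluriclosed metric of vanishing Bismut Ricci form.
\end{corollary}

Writing $\omega=\omega_0+\ddb\varphi$, with $\rho_0$ the Ricci form of $\omega_0$, equation \eqref{GK} becomes the system
$$F=\log\tfrac{\omega^3}{\omega_0^3},\qquad \Delta F=\tr_\omega\rho_0-s,\qquad \Delta s=\sigma_2(\rho_0-\ddb F).$$
The first two equations are those of \cite{CC,Shen}, but $s$ is now an unknown with no a priori upper bound. The central step in those papers is to estimate a weighted gradient $e^{A(F)}|\partial F|^2$ together with the trace of the metric, with the weight chosen so that the bad terms cancel or are absorbed. We add the scalar curvature to this quantity. For the weight $e^{F/2}$ of Chen--Cheng, the third equation is exactly what makes the new terms cancel.

Section 2 fixes notation and puts \eqref{GK} in a weak form on the polygon.

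In Section 3, we show that (S) implies a uniform stability inequality and that it is automatic in the situation of Theorem \ref{auto}. We also construct a continuity path. The reduction to creases goes back to Donaldson \cite{D02}. For $L$, we carry it out with Minty's device \cite{Minty} of extending monotone maps by Kirszbraun's theorem.

In Section 4, we obtain integral bounds by using the symplectic potential as a test function, as Donaldson does for Abreu's equation.

In Section 5, we bound the trace, the gradient of $F$ and the scalar curvature, with explicit dependence on the $C^0$ norms of $F$ and $\varphi$. In Section 6, we combine this dependence with a sublinear growth estimate for $F$ to bound those norms. Section 7 completes the proofs.

\section{Preliminaries}

We recall the standard description of toric metrics \cite{Gu,Ab,ACGT}. Let $E_a$ be the edge on which $\ell_a=0$, and let $d\sigma$ be the measure on $\partial P$ for which $d\sigma\,d\ell_a=dx$ along $E_a$. Put $u_0=\sum_a\ell_a\log\ell_a$. A \textit{symplectic potential} is a function $u$ with $u-u_0\in C^\infty(\oP)$ whose Hessian is positive definite on $P$ and along the interior of each edge. Let $\phi(t)$ be its Legendre transform, so that
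$$t=\nabla u(x),\qquad x=\nabla\phi(t),\qquad H:=(\nabla^2u)^{-1}=\nabla^2\phi .$$
Where $\omega_\Sigma=\ddb\kappa$, there are holomorphic fibre coordinates with $t_i=\log|z_i|^2+p_i\kappa$. The toric metric of $u$ is
\begin{equation}\label{ansatz}
\omega=w_0\,\omega_\Sigma+\ddb\phi=w(x)\,\omega_\Sigma+H^{ij}\sqrt{-1}\,\partial t_i\wedge\bar\partial t_j .
\end{equation}
It is a smooth orbifold metric on $X$. Objects attached to $u_0$ carry the subscript $0$. The toric metrics are exactly the K\"ahler metrics $\omega_0+\ddb\varphi$ with $\varphi$ a smooth invariant function on $Y$. Here $\varphi=\phi-\phi_0$, and $\sup|\varphi|=\sup|u-u_0|$. Adding an affine function to $u$ changes $\omega$ by an automorphism. The measure $\omega^3$ pushes forward to a fixed multiple of $w\,dx$.

We write $A:B$ for the contraction of two matrices, and we omit $dx$ from integrals over $P$. Set
$$\Psi=-\log(w\det H),\qquad r=\nabla_t\Psi=H\nabla_x\Psi .$$
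The functions $H$, $r$ and $\Psi+\sum\log\ell_a$ are smooth on $\oP$. On $E_a$ we have $H\nu_a=0$ and $\nu_a\cdot r=-1$. Since $\rho=k\omega_\Sigma+\ddb\Psi$, the eigenvalues of $\rho$ with respect to $\omega$ are $(k+p\cdot r)/w$ and those of $Dr=\partial r/\partial x$. In particular, $ws=k+\dv(wr)$. For a function $f$ on $\oP$,
\begin{equation}\label{lap}
\Delta f=\tfrac1w\dv(wH\nabla f)=H:\nabla^2f-r\cdot\nabla f .
\end{equation}

Call a Lipschitz vector field $q$ on $\oP$ \textit{admissible} if $\nu_a\cdot q=-1$ on each $E_a$. Define bounded functions $s_q,\sigma_q$ by
$$\big(w+\eps(k+p\cdot q)\big)\det(I+\eps Dq)=w\big(1+\eps s_q+\eps^2\sigma_q+O(\eps^3)\big),$$
so that $ws_q=k+\dv(wq)$, and put
$$L_q(f)=2\int_Pw\,(\sigma_qf+s_q\,q\cdot\nabla f).$$
The functional $L_q$ is continuous on $W^{1,1}(P)$, so it is defined on symplectic potentials.

\begin{lemma}\label{ids}
For every admissible $q$, every toric metric and every $f\in C^2(\oP)$,
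\begin{align}
L(f)&=L_q(f)+\int_Pw\,(q\otimes q):\nabla^2f,\label{id1}\\
K(f)&=\int_Pw\,(sf+H:\nabla^2f),\label{id2}\\
L(f)&=2\int_Pw\,(\sigma_2(\rho)-\Delta s)f+\int_Pw\,(2sH+r\otimes r):\nabla^2f.\label{id3}
\end{align}
\end{lemma}
\begin{proof}
For small $|\eps|$, the map $x\mapsto x+\eps q(x)$ is bi-Lipschitz from $P$ onto $P_\eps$. Changing variables and expanding in $\eps$ gives \eqref{id1} and $K(f)=\int_Pw(s_qf+q\cdot\nabla f)$. Now take $q=r$, for which $s_q=s$ and $\sigma_q=\sigma_2(\rho)$. Substitute $r\cdot\nabla f=H:\nabla^2f-\Delta f$ from \eqref{lap}, and use that $\Delta$ is symmetric with respect to $w\,dx$.
\end{proof}

To use a symplectic potential $u$ as a test function, we approximate it by
\begin{equation}\label{approx}
u-u_0+\sum_a(\ell_a+\eta)\log(\ell_a+\eta),\qquad \eta\to0^+ .
\end{equation}
These functions converge to $u$ uniformly and in $W^{1,1}$. By dominated convergence, their Hessians converge when integrated against a bounded matrix field $S$ with $S(\nu_a,\nu_a)=O(\ell_a)$ for all $a$. In particular, \eqref{id2} holds when $f$ is a symplectic potential.

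Finally, we write $K$ and $L$ explicitly. Let $b:\partial P\to\mathbb R^2$ be the continuous map that is affine on each $E_a$ and satisfies $\nu_a\cdot b=-1$ there. Then $y\mapsto y_\eps=y+\eps b(y)$ maps $\partial P$ onto $\partial P_\eps$. Near $\partial P$ we have $w\,dx=J(y,\eps)\,d\sigma(y)\,d\eps$, where $J$ is polynomial in $\eps$ and $J(y,0)=w(y)$. Therefore
\begin{equation}\label{Lbdry}
K(f)=\int_{\partial P}wf\,d\sigma+k\int_Pf,\qquad
L(f)=\int_{\partial P}(w\,b\cdot\nabla f+\mu f)\,d\sigma,
\end{equation}
where $\mu=\partial_\eps J(\cdot,0)+2k$. We use \eqref{Lbdry} to define $L$ on all creases. This definition is continuous in $\ell$, and it agrees with the original one when $\{\ell=0\}$ avoids the vertices.

Below, $c$ and $C$ are positive constants that do not depend on the solution being estimated.

\section{Stability of the polygon}

In this section we assume (F) and draw out the consequences of (S). Orient $\partial P$ counterclockwise and write $(\alpha,\beta)^\perp=(\beta,-\alpha)$.

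Since $L(1)=0$, there is a function $M$ on $\partial P$ with $dM=\mu\,d\sigma$. Since $L(x_1)=L(x_2)=0$, there is a Lipschitz map $V:\partial P\to\mathbb R^2$ with $dV^\perp=w\,b\,d\sigma-M\,dy$. Integrating by parts in \eqref{Lbdry}, we get
\begin{equation}\label{LV}
L(f)=\oint_{\partial P}\nabla f\cdot dV^\perp .
\end{equation}
For distinct $y,z\in\partial P$, put
$$\Gamma(y,z)=\frac{(z-y)\cdot(V(z)-V(y))}{|z-y|^2}.$$
If $y$ and $z$ do not lie on a common edge and $\ell(x)=(x-y)\cdot(z-y)^\perp$, then \eqref{LV} gives $L(\ell_+)=|z-y|^2\,\Gamma(y,z)$. Note also that $L(\ell_+)=L((-\ell)_+)$ by (F).

\begin{lemma}\label{local}
We have $\Gamma(y,z)\ge c$ whenever $y$ and $z$ lie on a common edge or are sufficiently close. Consequently, \emph{(S)} holds if and only if $\inf\Gamma>0$.
\end{lemma}
\begin{proof}
If $e$ is the oriented unit tangent of $E_a$, then $e^\perp=-\nu_a/|\nu_a|$. Hence $e\cdot dV=e^\perp\cdot dV^\perp=w\,d\sigma/|\nu_a|$, which settles the case of a common edge.

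Let $v$ be the vertex $E_1\cap E_2$, and let $e_1,e_2$ be the basis dual to $\nu_1,\nu_2$, so that $b(v)=-e_1-e_2$. Take $y=v+\alpha e_1$ and $z=v+\beta e_2$ with $\alpha,\beta>0$ small. Up to sign and a fixed factor, $\ell=\alpha\beta-\beta\ell_1-\alpha\ell_2$. For this function, \eqref{Lbdry} gives
$$L(\ell_+)=|\det(e_1,e_2)|\,w(v)(\alpha+\beta)^2+O((\alpha+\beta)^3).$$
This settles the case of close points. The last assertion follows by compactness.
\end{proof}

\begin{prop}\label{autoS}
If $p=0$ and $k\le0$, then \emph{(F)} implies \emph{(S)}.
\end{prop}
\begin{proof}
Let $\xi\ne0$ be a linear function with range $(\gamma_-,\gamma_+)$ on $P$. We claim that $\gamma\mapsto L((\xi-\gamma)_+)$ is concave on this interval. By continuity, we may assume that $\xi$ is not constant on any edge.

Put $I(\eps,\gamma)=\int_{P_\eps}(\xi-\gamma)_+$. Since $w$ is constant, $L((\xi-\gamma)_+)=w\,\partial_\eps^2I+2k\,\partial_\eps I$ at $\eps=0$. The function $\partial_\eps I=\int_{\partial P}(\xi-\gamma)_+d\sigma$ is convex in $\gamma$, so the second term is concave. For the first term we use the vertex formula for integrals over a polygon \cite{Law}. With $e_1,e_2$ the edge vectors at $v$ as above, it reads
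$$I(\eps,\gamma)=\frac16\sum_v\frac{|\det(e_1,e_2)|}{\xi(e_1)\xi(e_2)}\big(\xi(v+\eps b(v))-\gamma\big)_+^3 .$$
Thus
$$\partial_\eps^2I(0,\gamma)=\sum_v\frac{|\det(e_1,e_2)|\,\xi(b(v))^2}{\xi(e_1)\xi(e_2)}\,(\xi(v)-\gamma)_+ .$$
At a vertex with $\gamma_-<\xi(v)<\gamma_+$ we have $\xi(e_1)\xi(e_2)<0$. The other two vertices contribute functions that are affine on the interval. This proves the claim.

By Lemma \ref{local}, our concave function is positive near both ends of the interval. It is therefore positive throughout.
\end{proof}

From now until the end of Section 6, we assume both (F) and (S). The next lemma will let us run the continuity method without knowing in advance that the class contains a metric of positive scalar curvature. That property is itself a stability condition \cite{Sha}.

\begin{lemma}\label{jensen}
We have $K(1)>0$, and there is a point $x_*\in P$ such that $K(f)\ge K(1)f(x_*)$ for all convex $f\in C(\oP)$.
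\end{lemma}
\begin{proof}
For $k\ge0$ this is Jensen's inequality, so let $k<0$. For a crease $\ell_+$ and small $|\eps|$, the integral $\int_{P_\eps}\ell_+(w+\eps k)$ is the volume of
$$\{(x,\alpha,\beta):\ x\in P_\eps,\ 0\le\alpha\le\ell(x),\ 0\le\beta\le w(x)+\eps k\}\subset\mathbb R^4 .$$
These sets are parallel slices of a convex set in $\mathbb R^5$. By Brunn--Minkowski, the volume is log-concave in $\eps$, and so
\begin{equation}\label{BM}
K(\ell_+)^2\ge L(\ell_+)\int_Pw\,\ell_+>0 .
\end{equation}
The set of creases is connected, and $K$ is positive on a small crease at a vertex by \eqref{Lbdry}. Hence $K$ is positive on all creases.

Now take $\ell=\ell_a-\delta$ with $\delta\to0^+$. Then $L(\ell_+)=L((-\ell)_+)\to\int_{E_a}w\,d\sigma>0$, so \eqref{BM} gives $K(\ell_a)>0$. The constant $1$ is a positive combination of the $\ell_a$. It follows that $K(1)>0$ and that $x_*=K(x)/K(1)$ lies in $P$.

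Given a convex $f$, choose finitely many points of $\partial P$, including the vertices. Let $\hat f\ge f$ be the largest convex function that equals $f$ at these points. It is piecewise affine, and its pieces are separated by chords that do not cross. So $\hat f$ is a sum of creases and of its affine piece at $x_*$. This gives
$$K(\hat f)\ge K(1)\hat f(x_*)\ge K(1)f(x_*).$$
As the points become dense, $\hat f\to f$ uniformly on $\partial P$. Since $k<0$ and $\hat f\ge f$, we get $K(f)\ge\limsup K(\hat f)$.
\end{proof}

We move the origin to $x_*$. A symplectic potential is \textit{normalized} if $u\ge u(0)=0$, and we then write $\|u\|=\int_{\partial P}u\,d\sigma$. Convexity gives, for $\frac12\le\vartheta<1$ and small $\delta$,
\begin{equation}\label{conv1}
\int_P(u+|\nabla u|)\le C\|u\|,\quad \int_{P\setminus\vartheta P}u\le C(1-\vartheta)\|u\|,\quad \sup_{|x|\le\delta}u\le C\delta\|u\| .
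\end{equation}
If $P'$ is $\vartheta P$, or $P_\eps$ with $\eps<0$ small, we also have
\begin{equation}\label{conv2}
\int_{\partial P'}(u+|\nabla u|)\le C\int_{P'}\tr\nabla^2u .
\end{equation}
Indeed, by the Poincar\'e and trace inequalities, the right side controls $\nabla u-\xi$ in $L^1(P')$ and in $L^1(\partial P')$ for some constant vector $\xi$. The interior gradient estimate for the convex function $u-\xi\cdot x$ then controls $|\xi|=|\nabla u(0)-\xi|$. Finally, $u\le x\cdot\nabla u$.

\begin{prop}\label{unif}
There are an admissible field $q$ and a constant $c_0>0$ such that $L_q(u)\ge 2c_0\|u\|$ for all normalized symplectic potentials $u$.
\end{prop}
\begin{proof}
Let $\eps<0$ be small and regard $V$ as a map on $\partial P_\eps$ through $y\mapsto y_\eps$. By Lemma \ref{local},
$$(z_\eps-y_\eps)\cdot(V(z)-V(y))\ge c|z_\eps-y_\eps|^2 .$$
Hence, for a small fixed $\eta>0$, the map $\mathrm{id}-\eta V$ has Lipschitz constant at most $1-c$ on $\partial P_\eps$. By Kirszbraun's theorem \cite{Kir}, it extends to $P_\eps$ with the same Lipschitz constant. This extends $V$ to a Lipschitz map on $P_\eps$ with $\xi\cdot DV\xi\ge c|\xi|^2$ almost everywhere.

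Put $N_\eps=\int_{\partial P}|\nabla u(y_\eps)|\,d\sigma(y)$. Stokes' theorem and \eqref{conv2} give
$$\oint_{\partial P_\eps}\nabla u\cdot dV^\perp=\int_{P_\eps}\mathrm{cof}(\nabla^2u):DV\ge c\int_{P_\eps}\tr\nabla^2u\ge cN_\eps .$$
Let $g(y,\eps)=u(y_\eps)$, and let a prime denote $\partial_\eps$. Since $dy_\eps=dy+\eps\,db$, the integration by parts that led to \eqref{LV} now yields
\begin{equation}\label{shift}
\int_{\partial P}(wg'+\mu g)\,d\sigma=\oint_{\partial P_\eps}\nabla u\cdot dV^\perp+O(|\eps|N_\eps)\ge cN_\eps .
\end{equation}

For a small $\delta>0$, let $\chi(\eps)=1+\eps/\delta$. Define $q(y_\eps)=\chi(\eps)b(y)$ for $-\delta\le\eps\le0$, and $q=0$ on $P_{-\delta}$. This field is admissible. For a function in $C^2(\oP)$ in place of $u$, formulas \eqref{id1} and \eqref{Lbdry} and an integration by parts in $\eps$ give
$$L_q(u)=\int_{\partial P}\int_{-\delta}^0\big(\mu\,(\chi^2g)'+(\chi^2J)'g'\big)\,d\eps\,d\sigma .$$
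By \eqref{approx}, this holds for $u$ as well. We have $J=w+O(\delta)$ and $\chi^2\le\delta(\chi^2)'$. So \eqref{shift} implies
$$L_q(u)\ge(c-C\delta)\int_{-\delta}^0(\chi^2)'N_\eps\,d\eps .$$
Fix $\delta$ with $C\delta\le c/2$. It remains to note that
$$\|u\|=\int_{\partial P}\int_{-\delta}^0(\chi^2g)'\,d\eps\,d\sigma\le C\int_{-\delta}^0(\chi^2)'N_\eps\,d\eps .\qedhere$$
\end{proof}

We fix this $q$. We will solve a family of equations
\begin{equation}\label{path}
\sigma_2(\rho)-\Delta s+\tau s=A(x),\qquad s+\tau>0,
\end{equation}
with $\tau\ge0$ and $A\in C^\infty(\oP)$. Put $D(f)=\tau K(f)-\int_PwAf$. By Lemma \ref{ids}, a solution satisfies
\begin{equation}\label{weak}
\int_Pw\,\big(2(s+\tau)H+r\otimes r\big):\nabla^2f=L(f)+2D(f),\qquad f\in C^2(\oP).
\end{equation}

\begin{lemma}\label{pathlem}
There is a piecewise linear path of pairs $(\tau,A)$, ending at $(0,0)$, with the following properties.
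\begin{itemize}
\item[(a)] The potential $u_0$ solves \eqref{path} at the initial point.
\item[(b)] Except at the final point, $\tau>0$ and $A\ge-\tau^2/2$.
\item[(c)] $D$ vanishes on affine functions, and $L_q(u)+2D(u)\ge c_0\|u\|$ for all normalized symplectic potentials $u$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $u$ be normalized. By \eqref{id2}, we have $\int_PwH_0:\nabla^2u\ge c\|u\|-C\int_Pu$. By \eqref{conv1} and \eqref{conv2},
$$\int_Pu\le C(1-\vartheta)\|u\|+C_\vartheta\int_PwH_0:\nabla^2u .$$
Taking $\vartheta$ close to $1$, we get $\int_PwH_0:\nabla^2u\ge c\|u\|$.

Let $Z=\sigma_2(\rho_0)-\Delta_0s_0$, viewed as a function on $\oP$. The initial point is $(\tau_1,Z+\tau_1s_0)$, with $\tau_1$ so large that (a) and (b) hold and
$$D(u)=\tau_1\int_PwH_0:\nabla^2u-\int_PwZu\ge0 .$$
This $D$ vanishes on affine functions by (F) and \eqref{id3}.

Next, for small $\eta>0$, choose a positive $h\in C^\infty(\oP)$ such that $wh\,dx$ has mass $K(1)$ and barycentre $0$. We take $wh$ to be $\eta$ plus a bump function supported in $\{|x|\le C\eta\}$. Then $K(f)=\int_Pwhf$ for affine $f$. By Lemma \ref{jensen} and \eqref{conv1},
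$$K(u)-\int_Pwhu\ge-C\eta\|u\| .$$
Fix $\eta$ with $2C\tau_1\eta\le c_0$. The path goes linearly from the initial point to $(\tau_1,\tau_1h)$, and from there linearly to $(0,0)$. Property (c) follows from Proposition \ref{unif}.
\end{proof}

In the next three sections, $u$ is a normalized solution of \eqref{path} at some point of this path.

\section{Integral bounds on the potential}

In this section we bound $\|u\|$ and the Dirichlet energy of $F=\log(\omega^3/\omega_0^3)$.

\begin{lemma}\label{L1}
We have $\ \|u\|+\int_Pw\,\nabla^2u(r-q,r-q)\le C$.
\end{lemma}
\begin{proof}
Take $f=|x|^2$ in \eqref{weak} and in \eqref{id2}. Since $s+\tau>0$, we obtain
$$\int_P(1+s+\tau)\tr H\le C .$$
Also $\tr H\ge2\sqrt{\det H}\ge ce^{-\Psi/2}$. With $\Psi_-=\max(-\Psi,0)$, it follows that
\begin{equation}\label{psiminus}
\int_P(1+s+\tau)\Psi_-\le C .
\end{equation}
In the other direction, \eqref{id2} for the metric $\omega_0$ gives
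\begin{equation}\label{H0u}
\int_PwH_0:\nabla^2u\le C\|u\| .
\end{equation}
For every $\eta>0$ we have $\Psi-\Psi_0=\log\det(H_0\nabla^2u)\le\eta H_0:\nabla^2u+C_\eta$ as functions of $x$. Since $\Psi_0$ is integrable, we conclude that
\begin{equation}\label{psiL1}
\int_P|\Psi|\le C\eta\|u\|+C_\eta .
\end{equation}

Now subtract \eqref{id1} from \eqref{weak}. The matrix field $S=2(s+\tau)H+r\otimes r-q\otimes q$ satisfies $S(\nu_a,\nu_a)=O(\ell_a)$, so we may take $f=u$. Because $\nabla^2u\cdot r=\nabla\Psi$,
$$S:\nabla^2u=4(s+\tau)+2\nabla\Psi\cdot(r-q)-\nabla^2u(r-q,r-q).$$
We integrate the middle term by parts. There is no boundary contribution, since $\nu_a\cdot(r-q)=O(\ell_a)$ and $\Psi$ has logarithmic growth. As $\dv(w(r-q))=w(s-s_q)$, the result is
$$L_q(u)+2D(u)+\int_Pw\,\nabla^2u(r-q,r-q)=4\int_Pw(s+\tau)+2\int_Pw(s_q-s)\Psi .$$
Here $\int_Pws=K(1)$, and $(s_q-s)\Psi\le C|\Psi|+(s+\tau)\Psi_-$. By \eqref{psiminus} and \eqref{psiL1}, the right side is at most $C\eta\|u\|+C_\eta$. The lemma follows from Lemma \ref{pathlem}(c) on taking $\eta$ small.
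\end{proof}

\begin{lemma}\label{fisher}
We have $\int_X|\partial F|^2_\omega\,\omega^3\le C$.
\end{lemma}
\begin{proof}
For $x\in P$, let $t=\nabla u(x)$ and $\hat x=\nabla\phi_0(t)$. Then $\nabla_tF=r_0(\hat x)-r(x)$ and $|\partial F|_\omega^2=\nabla^2u(\nabla_tF,\nabla_tF)$.

Cover $\oP$ by closed sets $U_v$, one for each vertex $v$, such that $U_v$ meets only the two edges through $v$. Let $e_1,e_2$ be the edge vectors at $v$. By Lemma \ref{L1} and convexity, $u$ is uniformly bounded on compact subsets of $\oP$ that avoid the vertices. So for $x\in U_v\cap P$ and a small fixed $\eta$,
$$t\cdot e_i\le u(x+\eta e_i)/\eta\le C .$$
These two inequalities describe a bounded polydisc in the affine chart of $Y$ at $v$. Hence $\hat x$, like $x$, stays a definite distance from the edges not through $v$.

On $U_v$, write
$$r-r_0(\hat x)=(r-q)+\xi_1+\xi_2,\qquad \xi_1=q(x)-b(v),\quad \xi_2=b(v)-r_0(\hat x).$$
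For the two edges through $v$, we have $|\nu_a\cdot\xi_1|\le C\ell_a(x)$ and $|\nu_a\cdot\xi_2|\le C\ell_a(\hat x)$. Since $\nabla^2u_0=\sum\nu_a\otimes\nu_a/\ell_a$, it follows that $\xi_1\otimes\xi_1\le CH_0(x)$ and $\xi_2\otimes\xi_2\le CH_0(\hat x)$. Moreover, $H_0(\hat x):\nabla^2u\le\tr_\omega\omega_0$. Therefore
$$|\partial F|^2_\omega\le C\big(\nabla^2u(r-q,r-q)+H_0(x):\nabla^2u+\tr_\omega\omega_0\big).$$
The integrals of the first two terms are bounded by Lemma \ref{L1} and \eqref{H0u}. The integral of the third is cohomological.
\end{proof}

\section{$L^\infty$ bound on the trace}

In this section we estimate the trace together with $|\partial F|^2$, following the idea of \cite[Section 4]{CC} and \cite[Section 6]{Shen}, and we include the scalar curvature in the same quantity. The computation does not use the torus action. Norms and covariant derivatives are those of $\omega$.

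Fix a large constant $m$ and put
$$\theta=\rho_0+m\omega_0,\qquad T=\tr_\omega\theta,\qquad G=F-m\varphi .$$
Then
\begin{equation}\label{ddG}
\ddb G=\theta-\rho-m\omega,\qquad \Delta G=T-s-3m .
\end{equation}
We choose $m$ so that $m\omega_0\pm\rho_0\ge\omega_0$ and so that the bisectional curvature of the K\"ahler metric $\theta$ is at most $\frac14$. This is possible because $\theta/m\to\omega_0$ smoothly as $m\to\infty$.

\begin{lemma}\label{bochner}
The function $Q=e^{G/2}\big(|\partial G|^2+2T+2s\big)$ satisfies
$$e^{-G/2}\Delta Q\ge2\big(\Delta s-\sigma_2(\rho)\big)+\tfrac12T^2-\tfrac52m|\partial G|^2-5mT-ms .$$
\end{lemma}
\begin{proof}
We compute in an $\omega$-unitary frame, with repeated indices summed. For $W=|\partial G|^2+2T+2s$,
\begin{equation}\label{prod}
e^{-G/2}\Delta Q=\Delta W+\mathrm{Re}(W_iG_{\bar i})+\big(\tfrac12\Delta G+\tfrac14|\partial G|^2\big)W .
\end{equation}
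Let $f$ be the identity map from $(X,\omega)$ to $(X,\theta)$, with derivatives $f_i$ and $f_{ij}=f_{ji}$. Then $T=|f_i|^2$ and $T_j=\langle f_{ij},f_i\rangle$. Let $\mathcal R=R^\theta_{i\bar ij\bar j}$, so that $\mathcal R\le T^2/4$. The Bochner formula and the Chern--Lu formula \cite{Lu} give
\begin{align*}
\Delta|\partial G|^2&=|G_{ij}|^2+|G_{i\bar j}|^2+\rho_{i\bar j}G_{\bar i}G_j+2\mathrm{Re}\big((T-s)_iG_{\bar i}\big),\\
\Delta T&=|f_{ij}|^2+\langle\rho,\theta\rangle-\mathcal R .
\end{align*}
From \eqref{ddG} we obtain
\begin{align*}
|G_{i\bar j}|^2&=|\theta|^2+|\rho|^2-2\langle\rho,\theta\rangle-2mT+2ms+3m^2,\\
\mathrm{Re}(W_iG_{\bar i})&=\mathrm{Re}(G_{ij}G_{\bar i}G_{\bar j})+(\theta-\rho)_{i\bar j}G_{\bar i}G_j-m|\partial G|^2+2\mathrm{Re}\big((T+s)_iG_{\bar i}\big),\\
\big(\tfrac12\Delta G+\tfrac14|\partial G|^2\big)W&=\tfrac14|\partial G|^4+(T-\tfrac32m)|\partial G|^2+T^2-s^2-3m(T+s).
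\end{align*}
When these are inserted in \eqref{prod}, the terms $s_iG_{\bar i}$, $\rho_{i\bar j}G_{\bar i}G_j$ and $\langle\rho,\theta\rangle$ all cancel. We complete two squares, the second of which is
$$2\big|f_{ij}+\tfrac12(f_iG_j+f_jG_i)\big|^2=2|f_{ij}|^2+4\mathrm{Re}(T_iG_{\bar i})+T|\partial G|^2+\theta_{i\bar j}G_{\bar i}G_j .$$
This leaves the identity
\begin{align*}
e^{-G/2}\Delta Q={}&\big|G_{ij}+\tfrac12G_iG_j\big|^2+2\big|f_{ij}+\tfrac12(f_iG_j+f_jG_i)\big|^2+\big(2\Delta s+|\rho|^2-s^2\big)\\
&+T^2+|\theta|^2-2\mathcal R+3m^2-\tfrac52m|\partial G|^2-5mT-ms,
\end{align*}
which implies the lemma.
\end{proof}

\begin{prop}\label{trace}
If $B\ge1$ and $|F|+|\varphi|\le B$, then
$$|\partial G|^2+|s|\le e^{CB},\qquad e^{-CB}\omega_0\le\omega\le e^{CB}\omega_0 .$$
\end{prop}
\begin{proof}
By \eqref{path}, $\Delta s-\sigma_2(\rho)=\tau s-A\ge-C$. Let $B'=\sup|G|\le CB$ and $\beta=20m\,e^{B'-G/2}$. Then $me^{G/2}\le\beta/20$ and
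$$\Delta\beta=\beta\big(\tfrac14|\partial G|^2+\tfrac12(s+3m-T)\big).$$
Using Lemma \ref{bochner} and $s+\tau>0$, we find
$$\Delta(Q+\beta)\ge\tfrac12e^{G/2}T^2+\beta\big(\tfrac18|\partial G|^2+\tfrac14(s+\tau)-C(T+1)\big).$$
At a maximum of $Q+\beta$, this gives first $T\le Ce^{2B'}$ and then $|\partial G|^2+s+\tau\le Ce^{2B'}$. Hence $Q\le Ce^{5B'/2}$ on $X$, and so
$$|\partial G|^2+2T+2(s+\tau)\le Ce^{3B'} .$$
The bound on $T$ is the lower bound on $\omega$. The upper bound follows from $\omega^3=e^F\omega_0^3$.
\end{proof}

\section{$C^0$ bounds on $F$ and $\varphi$}

We now remove the hypothesis of Proposition \ref{trace}. Put
$$\Lambda=1+\sup F\ge1,\qquad d=1+\sup|\varphi| .$$

\begin{lemma}\label{dsmall}
We have $F\ge-Cd$, and $d\le\eta\Lambda+C_\eta$ for every $\eta>0$.
\end{lemma}
\begin{proof}
At a minimum of $F+m\varphi$,
$$0\le\Delta(F+m\varphi)\le\tau+3m-\tr_\omega\omega_0 .$$
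So $F\ge-C$ at that point, by the arithmetic-geometric mean inequality. This gives the first claim.

Since $|\nabla u_0|$ grows logarithmically at $\partial P$, we have $\int_Xe^{c|t|}\omega_0^3<\infty$ for small $c$. Hence
$$\int_Pe^{c|\nabla u|}\le C\int_Xe^{c|t|}e^F\omega_0^3\le Ce^\Lambda .$$
By Jensen's inequality, $\|\nabla u\|_{L^4(P)}\le C\Lambda$. The embedding $W^{1,4}(P)\subset C(\oP)$ is compact, so $\sup u\le\eta\|\nabla u\|_{L^4}+C_\eta\|u\|_{L^1}$. The second claim now follows from Lemma \ref{L1} and \eqref{conv1}.
\end{proof}

The next estimate comes from testing the equation against an auxiliary plurisubharmonic function whose Monge--Amp\`ere measure concentrates on one torus orbit of the fibre.

\begin{lemma}\label{growth}
For every $t_*\in\mathbb R^2$, we have $F(t_*)\le Cd^{1/4}(d+|t_*|)^{3/4}$.
\end{lemma}
\begin{proof}
Write $\{f,g\}=\mathrm{Re}(\sqrt{-1}\partial f\wedge\bar\partial g)$ and $\{f\}=\{f,f\}$. Let $\psi$ be a smooth invariant function on $Y$ such that
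\begin{equation}\label{psi}
\omega_\psi:=\omega_0+\ddb\psi\ge0,\qquad -C(1+|t|)\le\psi\le0 .
\end{equation}
Put $\mathcal E(\psi)=\int_X\{F\}\wedge\omega_\psi\wedge\omega$ and $\zeta=\psi-\varphi-d\le0$, so that $\ddb\zeta=\omega_\psi-\omega$.

Multiply \eqref{path} by $\zeta\omega^3$, use $\sigma_2(\rho)\,\omega^3=3(\rho_0-\ddb F)^2\wedge\omega$, and integrate by parts. This gives
\begin{align*}
&\int_X(s+\tau)\Delta\zeta\,\omega^3+3\int_X\{F\}\wedge(\omega_\psi-\omega)\wedge\omega\\
&\qquad=3\int_X\zeta\,\rho_0^2\wedge\omega+6\int_X\{\zeta,F\}\wedge\rho_0\wedge\omega+\int_X\zeta(\tau s-A)\,\omega^3 .
\end{align*}
Since $\Delta\zeta\ge-3$, Lemma \ref{fisher} shows that the left side is at least $3\mathcal E(\psi)-C$.

On the right, $\int_X|t|\,\omega^3\le C\int_P|\nabla u|\le C$ and $\tau s-A\ge-C$, so the last term is at most $Cd$. The first term is also at most $Cd$, because
$$\int_X|\psi|\,\omega_0^2\wedge\omega=\int_X|\psi|\,\omega_0^3-\int_X\varphi\,(\omega_\psi-\omega_0)\wedge\omega_0^2\le Cd .$$
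For the middle term, we use Cauchy--Schwarz and $\int_X\{\zeta\}\wedge\omega_0\wedge\omega\le C\sup|\zeta|$. Altogether,
$$\mathcal E(\psi)\le Cd+C\,\mathcal E(0)^{1/2}(d+\sup|\psi|)^{1/2}.$$
The case $\psi=0$ gives $\mathcal E(0)\le Cd$, and therefore
\begin{equation}\label{Epsi}
\mathcal E(\psi)\le Cd^{1/2}(d+\sup|\psi|)^{1/2}.
\end{equation}

Next, we have
$$\int_XF\,\omega_\psi^2\wedge\omega_\Sigma=\int_XF\,\omega_0^2\wedge\omega_\Sigma-\int_X\{F,\psi\}\wedge(\omega_0+\omega_\psi)\wedge\omega_\Sigma .$$
The first term on the right is at most $C\int_Xe^F\omega_0^3\le C$. Since $\omega_\Sigma\le C\omega$, Cauchy--Schwarz bounds the second by $C(\mathcal E(0)+\mathcal E(\psi))^{1/2}(\sup|\psi|)^{1/2}$. By \eqref{Epsi},
\begin{equation}\label{avg}
\int_XF\,\omega_\psi^2\wedge\omega_\Sigma\le Cd^{1/4}(d+\sup|\psi|)^{3/4}.
\end{equation}

It remains to choose $\psi$. Fix $\delta>0$ with $\{|x|\le2\delta\}\subset P$, so that $2\delta|t|-C\le\phi_0\le C(1+|t|)$. For $0<\eta<1$, let $\phi_*$ be a regularized maximum of
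$$\phi_0(t)-\phi_0(t_*)-C_1\qquad\text{and}\qquad \delta\sqrt{|t-t_*|^2+\eta^2}.$$
For a large uniform $C_1$, the function $\phi_*$ equals the second entry on $\{|t-t_*|\le1\}$. It equals the first entry outside a compact set. It is also convex, with gradient in $\oP$. Hence
$$\psi=\phi_*-\phi_0-\delta|t_*|-C_2$$
is smooth on $X$ and satisfies \eqref{psi} for a uniform $C_2$. Moreover, $\sup|\psi|\le C(1+|t_*|)$.

The measure $\omega_\psi^2\wedge\omega_\Sigma$ has fixed total mass and pushes forward to a constant multiple of $\det\nabla^2\phi_*\,dt$. On $\{|t-t_*|\le1\}$, the latter converges to a point mass of size $\pi\delta^2$ at $t_*$ as $\eta\to0$. Since $F\ge-Cd$, the lemma follows from \eqref{avg}.
\end{proof}

\begin{prop}\label{apriori}
We have $C^{-1}\omega_0\le\omega\le C\omega_0$, and $\|\varphi\|_{C^j(X,\omega_0)}\le C_j$ for every $j$.
\end{prop}
\begin{proof}
By Lemma \ref{dsmall}, $|F|+|\varphi|\le C\Lambda$. Proposition \ref{trace} then gives $|\partial G|_{\omega_0}\le e^{C\Lambda}$. So $G\ge\sup G-1$ on an $\omega_0$-ball of radius $e^{-C\Lambda}$. This ball contains a point at distance at least $e^{-C'\Lambda}$ from the toric boundary divisor. Its coordinate $t_*$ satisfies
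$$|t_*|\le C\Lambda,\qquad F(t_*)\ge\Lambda-Cd .$$
Lemma \ref{growth} now gives $\Lambda\le Cd^{1/4}\Lambda^{3/4}$, that is, $\Lambda\le Cd$. Taking $\eta$ small in Lemma \ref{dsmall}, we conclude that $\Lambda+d\le C$.

By Proposition \ref{trace}, $\omega$ is uniformly equivalent to $\omega_0$, and $s$ and $\partial G$ are bounded. Elliptic estimates for the Laplacian of $\omega_0$ bound $\partial\varphi$, so $F$ is uniformly Lipschitz. Uniform equivalence of the metrics and a H\"older bound on $F$ imply a $C^{2,\alpha}$ bound on $\varphi$ for some $\alpha>0$ \cite{Wang,TWWY}. This is an interior estimate, and we apply it in orbifold charts.

The equation $\Delta F=\tr_\omega\rho_0-s$ now bounds $F$ in $W^{2,l}$ for all finite $l$. So $\rho$ is bounded in every $L^l$, and \eqref{path} bounds $s$ in every $W^{2,l}$. Note that $x=\nabla\phi_0+\nabla_t\varphi$ involves only first derivatives of $\varphi$. Schauder estimates for $F$, $\varphi$ and $s$ in turn give all higher derivatives.
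\end{proof}

\section{Existence of solutions}

In this section we complete the continuity method and prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
If a toric GK metric exists, then \eqref{id3} gives
$$L(f)=\int_Pw\,(2sH+r\otimes r):\nabla^2f .$$
This implies (F). Mollifying a crease expresses $L(\ell_+)$ as the integral of a positive function over the chord $\{\ell=0\}\cap P$, which implies (S).

Conversely, assume (F) and (S). Consider the set of points on the path of Lemma \ref{pathlem} at which \eqref{path} has a toric solution. It contains the initial point.

\textit{Openness.} Let $\mathcal N(u)=\sigma_2(\rho)-\Delta s+\tau s$, as a function on $\oP$. Under a variation $\dot u=v\in C^\infty(\oP)$,
$$\dot H=-H\nabla^2v\,H,\qquad \dot r_v=H\big(\nabla(H:\nabla^2v)-\nabla^2v\cdot r\big),\qquad w\dot s=\dv(w\dot r_v),$$
and $\dot r_v$ is tangent to the edges. Differentiate \eqref{id2} and \eqref{id3}, and integrate the term containing $\dot s$ by parts. This gives
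$$\int_Pwf\,\dot{\mathcal N}(v)=\int_Pw\Big((s+\tau)\tr\big(H\nabla^2v\,H\nabla^2f\big)+\nabla^2u(\dot r_v,\dot r_f)\Big),$$
a toric form of the positivity found in \cite{ALL}. Since $s+\tau>0$, the operator $\dot{\mathcal N}$ is symmetric and its kernel consists of the affine functions.

Regard $\mathcal N-A(x)$ as an operator on invariant potentials $\varphi\in C^{6,\alpha}(Y)$. At a solution, its linearization is $-\dot{\mathcal N}$, which is elliptic of order six. By the implicit function theorem, for nearby $(\tau,A)$ we can solve $\mathcal N-A=\ell(x)$ with $\ell$ affine. By \eqref{id2}, \eqref{id3}, (F) and Lemma \ref{pathlem}(c), the function $\mathcal N-A$ is orthogonal in $L^2(w\,dx)$ to all affine functions. So $\ell=0$. The solution is smooth by elliptic regularity, and $s+\tau>0$ is an open condition.

\textit{Closedness.} By Proposition \ref{apriori}, any sequence of normalized solutions has a smoothly convergent subsequence. The limit solves the equation with $s+\tau\ge0$, and we must show that this inequality is strict. In dimension three, $\sigma_2(\rho)\le s^2/3$. If $\tau>0$ and $s=-\tau$ at some point, then at that point
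$$0\le\Delta s=\sigma_2(\rho)+\tau s-A\le\big(\tfrac13-1+\tfrac12\big)\tau^2<0,$$
which is impossible. At the final point of the path, we have $s\ge0$ and $\Delta s\le s^2/3$. Also $\int_Pws=K(1)>0$. The strong maximum principle gives $s>0$.

Thus \eqref{path} is solvable at $(\tau,A)=(0,0)$, where it is \eqref{GK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{auto}]
The first statement follows from Theorem \ref{main} and Proposition \ref{autoS}. For the second, take $p=0$ and $k=0$. The toric metrics are then products of a flat metric on $\Sigma$ with an invariant metric on $Y$, and \eqref{GK} on $X$ is equivalent to \eqref{GK} on $Y$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bhe}]
Take $p=0$, $k=0$ and $w=1$. Then $L(1)=\partial_\eps^2\,\mathrm{area}(P_\eps)$ depends only on the normals. Let $n_1,\dots,n_{12}$ be
$$(1,0),\ (2,1),\ (1,1),\ (1,2),\ (0,1),\ (-1,1),$$
followed by their negatives, with indices read modulo $12$. They define a smooth toric surface with twelve fixed points, so $L(1)=c_1^2=12-12=0$.

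Now use the $12j$ normals
$$jn_a+i(n_{a+1}-n_a),\qquad 1\le a\le12,\quad 0\le i<j .$$
Multiplying all normals by $j$ only rescales $L(1)$. Inserting a normal on the segment between two consecutive normals cuts off a triangle whose area is independent of $\eps$. Hence $L(1)=0$ still holds. Choose a centrally symmetric polygon with these normals, for instance one circumscribed about a circle. Then $L(x_1)=L(x_2)=0$, and Theorem \ref{auto} gives a GK metric on $Y$.

Let $Y_5$ be the unit circle orbibundle of $K_Y^{-1}$. It carries a $\mathbb T^3$-action with quotient $\oP$, and the isotropy circle over $E_a$ is generated by $(1,\nu_a)$. The differences of consecutive normals are primitive and generate $\mathbb Z^2$, so $Y_5$ is a simply connected manifold. It is spin, because $K_Y$ pulls back to a trivial bundle. By Oh's classification \cite{Oh}, a closed simply connected spin $5$-manifold with an effective $\mathbb T^3$-action whose quotient has $N$ edges is $\#_{N-3}(S^2\times S^3)$. Here $N=12j$.

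Finally, let $\eta$ be the connection form on $Y_5$ with curvature $-\rho$, and let $\gamma$ be the coordinate on $S^1$. By \cite{ABLS} and \cite[Section 2.1]{ALL}, a GK metric $g$ on $Y$ yields the Hermitian metric $s\,g+\eta^2+d\gamma^2$ on $S^1\times Y_5$, which is pluriclosed and has vanishing Bismut Ricci form.
\end{proof}

\end{document}
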